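\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bd}{\mathcal B}

\title{Weighted Eigenvalues and Uniqueness of KPP Steady States in Unbounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a strong KPP reaction with mildly regular behavior at $0$. We show that $-\Delta u=f(u)$, with a Dirichlet or Robin condition, has at most one bounded positive solution on every domain in $\R^n$ if and only if an explicit integral diverges. For Fisher's reaction $u(1-u)$ this happens exactly when $n\le 6$. When the integral converges, the complement of a suitable lattice of balls carries a continuum of solutions. This decides whether the spectral hypothesis in the uniqueness theorem of Berestycki and Graham can be removed. The same integral governs existence when the principal eigenvalue equals $f'(0)$. The construction adapts the weighted eigenvalue method that Dilts and Maxwell developed for prescribing scalar curvature.
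\end{abstract}

\section{Introduction}

The uniqueness problem for the Fisher--KPP equation can be put as follows: given a domain $\Omega\subseteq\R^n$, can there be more than one bounded positive solution of
\begin{equation}\label{eq:kpp}
-\Delta u=f(u)\ \text{ in }\Omega,\qquad \Bd u=0\ \text{ on }\partial\Omega\,?
\end{equation}
We call such solutions \emph{steady states}. The boundary operator is $\Bd u=\partial_\nu u+\alpha u$ with $0<\alpha<\infty$, or $\Bd u=u$, which we regard as the case $\alpha=\infty$. The reaction $f$ vanishes at $0$ and $1$ and is of \emph{strong KPP} type, meaning that $f(s)/s$ is strictly decreasing on $(0,1]$. The model is $f(s)=s-s^p$ with $p>1$. We write
\begin{equation}\label{eq:g}
\mu=f'(0),\qquad g(s)=\mu-\frac{f(s)}{s},
\end{equation}
so that the equation reads $-\Delta u-\mu u=-g(u)u$, with an absorption term on the right.

On a bounded domain everything is determined by the bottom $\Lambda(\Omega)$ of the spectrum of $-\Delta$. There is exactly one steady state if $\Lambda(\Omega)<\mu$, and none otherwise \cite{Ber81,BO86}. For periodic and more general media filling $\R^n$, uniqueness is known under spectral conditions at infinity \cite{BHR07}.

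Our concern is with arbitrary unbounded domains. These were studied by Berestycki and Graham \cite{BG22}, who proved the following when $\Omega$ is uniformly smooth.
\begin{enumerate}
\item A steady state exists if $\Lambda(\Omega)<\mu$, and none exists if $\Lambda(\Omega)>\mu$.
\item There is at most one steady state, provided $\mu$ lies outside the closure of the set of numbers $\Lambda(\Omega')$, where $\Omega'$ runs over the connected limits of translates of $\Omega$.
\end{enumerate}
Their work leaves open whether the proviso in the second statement is needed, and whether a steady state can exist when $\Lambda(\Omega)=\mu$. In both situations the ordinary first eigenvalue of $-\Delta-\mu$ degenerates to zero and gives no information.

The same degeneracy occurs for the conformal Laplacian of an asymptotically Euclidean manifold, and Dilts and Maxwell showed how to get around it \cite{DM15}. They attach to each measurable set a first eigenvalue with a decaying weight. They then prove that a decaying function $R'\le0$ is a conformal scalar curvature exactly when this eigenvalue is positive on $\{R'=0\}$, the set where their equation has no absorption. The sign of the eigenvalue on the whole manifold is irrelevant. The solution is found by minimization in the form $1+\xi$, with $\xi$ in a weighted space that does not contain the constants.

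To connect the two problems, suppose that $-\Delta U=\mu U$ has a positive decaying solution on $\Omega$ with $\Bd U=0$. For $f(s)=s-s^p$, the substitution $u=Uw$ turns \eqref{eq:kpp} into
\begin{equation}
-\operatorname{div}(U^2\nabla w)=-U^{p+1}w^p ,
\end{equation}
which has the form of a prescribed scalar curvature equation with a decaying negative coefficient. The absorption dies out near infinity, so a neighborhood of infinity plays the part of $\{R'=0\}$. If that neighborhood has a positive weighted eigenvalue, one expects a solution for each value of $w$ at infinity. Thus $U$ has to decay fast enough for the absorption to be negligible, and slowly enough for the eigenvalue to be positive. These demands turn out to be compatible exactly when
\begin{equation}\label{eq:I}
I(g)=\int_0^1 g(s)^{\frac{n-2}{2n-2}}\,s^{-\frac{n+1}{n-1}}\,ds
\end{equation}
is finite. Our results, each valid for every $\alpha\in(0,\infty]$, are as follows.
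\begin{itemize}
\item Every slowly varying positive radial function is comparable, away from the boundary, to a solution of $-\Delta U=\mu U$, $\Bd U=0$ on the complement of a lattice of balls (Proposition \ref{prop:profile}).
\item If $I(g)<\infty$, some uniformly smooth domain carries a continuum of steady states. It can be chosen with $\Lambda(\Omega)=\mu$ or with $\Lambda(\Omega)<\mu$.
\item If $I(g)=\infty$ and $f$ satisfies the regularity condition \eqref{eq:regular}, every domain carries at most one steady state. In the plane this holds for all strong KPP reactions (Theorem \ref{thm:main}).
\item Some domain with $\Lambda(\Omega)=\mu$ carries a steady state if and only if $I(g)<\infty$ (Theorem \ref{thm:class}).
\item For $f(s)=s-s^p$, uniqueness holds on all domains if and only if $(n-2)p\le n+2$.
\item For any domain and any strong KPP reaction $f$, uniqueness holds for the reaction $tf$ for all but countably many $t>0$ (Proposition \ref{prop:countable}).
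\end{itemize}

Several ingredients have antecedents besides \cite{DM15}. The uniqueness proof starts from a Caccioppoli inequality of the kind used in the plane by Berestycki, Caffarelli and Nirenberg \cite{BCN97}. On complete manifolds without boundary, such inequalities give uniqueness and nonexistence theorems for power nonlinearities under integral or volume growth conditions; see Brandolini, Rigoli and Setti \cite{BRS98} and Pigola, Rigoli and Setti \cite{PRS10}. What we add on this side is the exact threshold \eqref{eq:I}. On the other side, families of solutions caused by a decaying absorption coefficient go back to Ni \cite{Ni82}, and they also occur for inverse square potentials \cite{GV91,Cir14}. Ghoussoub and Gui \cite{GG98} and Barlow \cite{Bar98} showed that the Liouville theorem of \cite{BCN97} fails in higher dimensions. All of these examples use variable coefficients, whereas in \eqref{eq:kpp} only the domain is at our disposal.

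We do not treat the Neumann condition, for which uniqueness is known on uniformly smooth domains \cite{BG22}. If $n\ge3$, $I(g)=\infty$, and $g$ is so irregular that \eqref{eq:regular} fails, we obtain only a sufficient condition for uniqueness. It is stated after the proof of Theorem \ref{thm:main}.

\section{Strong KPP Reactions}

Throughout, $n\ge2$ and $f\in C^1([0,\infty))$. We assume that $f(0)=f(1)=0$, that $f<0$ on $(1,\infty)$, and that $f(s)/s$ is strictly decreasing on $(0,1]$. The function $g$ of \eqref{eq:g} is then continuous on $[0,1]$ and increases strictly from $0$ to $\mu>0$. We call $f$ \emph{regular} if
\begin{equation}\label{eq:regular}
\limsup_{s\to0}\frac{g(s/\kappa)}{g(s)}<1\qquad\text{for every }\kappa>1.
\end{equation}
This holds, for instance, whenever $g(s)\sim c\,s^{a}|\log s|^{b}$ with $a,c>0$ and $b\in\R$.

A \emph{gauge} is a continuous nondecreasing function $\omega:(0,1]\to(0,\infty)$, and $I(\omega)$ is defined as in \eqref{eq:I}. Note that $I(\omega)=\infty$ if $n=2$ or if $\omega$ is constant. A \emph{cutoff} is a compactly supported Lipschitz function on $\R^n$, and $B_r$ is the ball of radius $r$ about the origin.

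The integral $I$ enters both halves of the argument through the following radial profile.

\begin{lem}\label{lem:phi}
Let $n\ge3$ and let $\omega$ be a gauge. For all large $r$ there is a unique $\phi(r)\in(0,1]$ such that
\begin{equation}\label{eq:phi}
r^{n-1}\phi(r)^2\sqrt{\omega(\phi(r))}=1.
\end{equation}
The function $\phi$ is decreasing and locally Lipschitz, with $|\phi'|\le (n-1)\phi/(2r)$. Moreover, $\int^\infty\sqrt{\omega(\phi(r))}\,dr$ is finite if and only if $I(\omega)$ is.
\end{lem}

\begin{proof}
The function $s^2\sqrt{\omega(s)}$ is continuous, strictly increasing, and tends to $0$ with $s$. So $\phi$ is well defined and decreases to $0$. By \eqref{eq:phi}, $r^{n-1}\phi^2$ is nondecreasing, which gives the Lipschitz bound.

Put $X(s)=\omega(s)^{1/(2n-2)}$ and $Y(s)=s^{-2/(n-1)}$. The inverse of $\phi$ is $r=Y/X$, and $\sqrt\omega=X^{n-1}$. The part of $\int\sqrt{\omega(\phi)}\,dr$ on which $s_0\le\phi\le1$ is therefore the Stieltjes integral
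\[
-\int_{s_0}^1X^{n-1}\,d(Y/X)=J+\frac1{n-2}\int_{s_0}^1Y\,d(X^{n-2}),
\qquad J=-\int_{s_0}^1X^{n-2}\,dY .
\]
Integration by parts gives $0\le\int_{s_0}^1Y\,d(X^{n-2})\le X(1)^{n-2}+J$. Finally, $J\to\frac{2}{n-1}I(\omega)$ as $s_0\to0$.
\end{proof}

\begin{lem}[Liouville property]\label{lem:liouville}
Let $\omega$ be a gauge and let $h:\R^n\to[0,1]$ be measurable. Suppose that for every cutoff $\chi$,
\begin{equation}\label{eq:cacc}
\int\chi^2h^2\omega(h)\le\int|\nabla\chi|^2h^2 ,
\end{equation}
where $h^2\omega(h)=0$ on $\{h=0\}$. If $I(\omega)=\infty$, then $h=0$ almost everywhere.
\end{lem}

\begin{proof}
Suppose $h$ is not almost everywhere zero, and define
\[
S(r)=\int_{\partial B_r}h^2,\qquad M(r)=\int_{B_r}h^2\omega(h),\qquad y(r)=\int_r^\infty\frac{dt}{S(t)} .
\]
We consider only large $r$, for which $M(r)>0$. Given $R>r$ and $\delta>0$, let $\chi$ be the radial cutoff that equals $1$ on $B_r$, vanishes outside $B_R$, and has derivative proportional to $(S+\delta)^{-1}$ in between. Then \eqref{eq:cacc} gives $M(r)\int_r^R(S+\delta)^{-1}\le1$, and hence
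\begin{equation}\label{eq:My}
M(r)\,y(r)\le1 .
\end{equation}
With $\sigma=|\partial B_1|$ we have $S(r)\le\sigma r^{n-1}$. If $n=2$ this makes $y$ infinite, which contradicts \eqref{eq:My}. If $n\ge3$ it gives $y(r)\ge cr^{2-n}$. Set
\[
\beta=\frac1{n-1},\qquad \tau(r)=r\,y(r)^\beta .
\]
Then $\tau$ is locally absolutely continuous, $\tau'\le y^\beta$, and $\tau(r)\ge cr^\beta\to\infty$.

Let $s=\phi(\tau(r))$, with $\phi$ as in Lemma \ref{lem:phi}, so that $r^{n-1}y\,s^2\sqrt{\omega(s)}=1$. For almost every $r$ there are two possibilities. If $S\le2\sigma r^{n-1}s^2$, then
\[
\frac{|y'|}{y}=\frac1{Sy}\ge\frac{\sqrt{\omega(s)}}{2\sigma}.
\]
Otherwise the part of $\partial B_r$ where $h>s$ contributes at least $\sigma r^{n-1}s^2$ to $S$, and
\[
yM'\ge\sigma r^{n-1}y\,s^2\omega(s)=\sigma\sqrt{\omega(s)} .
\]
In either case, using \eqref{eq:My},
\[
\sqrt{\omega(\phi(\tau))}\;\tau'\le Cy^\beta\Big(\frac{|y'|}y+yM'\Big)\le C\big(y^{\beta-1}|y'|+M^{-1-\beta}M'\big).
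\]
The right-hand side is integrable near infinity because $y$ decreases, $M$ increases and $\beta>0$. Since $\tau\to\infty$, we conclude that $\int^\infty\sqrt{\omega(\phi(\tau))}\,d\tau<\infty$. By Lemma \ref{lem:phi}, this contradicts $I(\omega)=\infty$.
\end{proof}

When $\omega$ is constant, \eqref{eq:cacc} is homogeneous in $h$, and the lemma applies to every bounded $h\ge0$.

\section{The Weighted Eigenvalue of a Measurable Set}

A \emph{domain} is a connected open set $\Omega\subseteq\R^n$ whose boundary is locally of class $C^{2,\gamma}$ for some $\gamma\in(0,1)$. It is \emph{uniformly smooth} if this holds with uniform bounds. Solutions are classical up to the boundary, and functions on $\Omega$ are extended by zero when we apply Lemma \ref{lem:liouville}.

A \emph{test function} is an element of $H^1(\Omega)$ with bounded support, which must lie in $H^1_0(\Omega)$ if $\alpha=\infty$. We use the quadratic forms
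\begin{equation}
q(\xi)=\int_\Omega|\nabla\xi|^2+\alpha\int_{\partial\Omega}\xi^2,\qquad Q(\xi)=q(\xi)-\mu\int_\Omega\xi^2,
\end{equation}
with the boundary term omitted if $\alpha=\infty$. The same letters denote the associated bilinear forms. The number $\Lambda(\Omega)$ is the infimum of $q(\xi)/\int\xi^2$ over nonzero test functions. The next definition follows \cite[Section 3]{DM15}.

\begin{defn}
Let $V\subseteq\Omega$ be measurable, and let $T(V)$ be the space of test functions that vanish almost everywhere outside $V$. A \emph{weight} is a bounded measurable function $W\ge0$. The \emph{weighted eigenvalue} of $V$ is
\[
\lambda_W(V)=\sup\Big\{\lambda\in\R:\ Q(\xi)\ge\lambda\int W\xi^2\ \text{ for all }\xi\in T(V)\Big\}.
\]
\end{defn}

Shrinking $V$ cannot decrease $\lambda_W(V)$. For $W\equiv1$ we have $\lambda_W(\Omega)=\Lambda(\Omega)-\mu$, but a decaying weight can give a positive eigenvalue even when this number is zero. Our lower bounds come from dividing by a positive solution, which is the counterpart of a conformal change.

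\begin{lem}\label{lem:ground}
Let $u>0$ solve $-\Delta u=au$, $\Bd u=0$, with $a$ bounded. For every test function $\xi$ and every cutoff $\chi$,
\begin{align}
q(\xi)-\int a\xi^2&\ge\int u^2|\nabla(\xi/u)|^2,\label{eq:picone}\\
q(\chi u)-\int a\chi^2u^2&=\int|\nabla\chi|^2u^2 .\label{eq:cut}
\end{align}
\end{lem}

\begin{proof}
Multiplying the equation by $\chi^2u$ and integrating gives \eqref{eq:cut}. If $\alpha<\infty$, then $u>0$ on $\overline\Omega$ by Hopf's lemma, and multiplying by $\xi^2/u$ gives \eqref{eq:picone} with equality. If $\alpha=\infty$, the same computation applies to $\xi\in C^\infty_c(\Omega)$, and the general case follows by density and Fatou's lemma.
\end{proof}

\begin{cor}\label{cor:Lambda}
If $U>0$ solves $-\Delta U=\ell U$, $\Bd U=0$ for a constant $\ell$, then $\Lambda(\Omega)\ge\ell$. Equality holds if $U$ is bounded.
\end{cor}

\begin{proof}
The inequality follows from \eqref{eq:picone}. If it is strict, then \eqref{eq:cut} shows that $U$ satisfies \eqref{eq:cacc} with the constant gauge $\Lambda(\Omega)-\ell$. By Lemma \ref{lem:liouville}, $U$ is unbounded.
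\end{proof}

\begin{lem}[Comparison]\label{lem:compare}
Let $u,v>0$ solve $-\Delta u=au$ and $-\Delta v=a'v$, with $a,a'$ bounded and $\Bd u=\Bd v=0$. Let $\kappa>1$ and $h=(v-\kappa u)_+$. Then for every cutoff $\chi$,
\[
\int\chi^2(a-a')\,vh\le\int|\nabla\chi|^2h^2 .
\]
\end{lem}

\begin{proof}
The function $w=v-\kappa u$ satisfies $-\Delta w-aw=-(a-a')v$ and $\Bd w=0$. Multiplying by $\chi^2h$ gives
\[
q(\chi h)-\int a\chi^2h^2-\int|\nabla\chi|^2h^2=-\int\chi^2(a-a')\,vh .
\]
The first two terms have a nonnegative sum, by \eqref{eq:picone}.
\end{proof}

\begin{lem}\label{lem:one}
Every steady state satisfies $u\le1$.
\end{lem}

\begin{proof}
Let $\kappa>1$ and $h=(u-\kappa)_+$. Since $u$ is bounded, there is a $c>0$ with $-f(u)\ge ch$ wherever $h>0$. Thus
\[
c\int\chi^2h^2\le-q(u,\chi^2h)\le\int|\nabla\chi|^2h^2,
\]
and $h=0$ by Lemma \ref{lem:liouville}.
\end{proof}

\section{Prescribed Ground States}\label{sec:ground}

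In this section $n\ge3$. We construct domains on which the linear problem
\begin{equation}\label{eq:lin}
-\Delta U=\mu U\ \text{ in }\Omega,\qquad \Bd U=0\ \text{ on }\partial\Omega
\end{equation}
has a positive solution with a prescribed rate of decay.

Let $L>0$ and $0<\rho_-<\rho_+=L/4$. A family of radii $\rho=(\rho_z)$ in $[\rho_-,\rho_+]$, indexed by $z\in L\Z^n$, determines the \emph{perforated domain}
\[
\Omega(\rho)=\R^n\setminus\bigcup_z\overline{B}(z,\rho_z),
\]
which is uniformly smooth. We write $\Omega_\pm$ for the domains in which all radii equal $\rho_\pm$. Every perforated domain contains the connected set $G=\R^n\setminus\bigcup_zB(z,L/3)$. Let $C_z$ be the closed cube of side $L$ centered at $z$, and let $p_z=z+\frac L2e_1\in C_z\cap G$.

We fix $L$ and $\rho_-$ so that
\begin{equation}\label{eq:straddle}
\Lambda(\Omega_-)<\mu<\Lambda(\Omega_+).
\end{equation}
To see that this is possible, rescale the Poincar\'e inequality with a boundary term to obtain
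\[
\int_{C_z\cap\Omega_+}\xi^2\le C(n)\Big(L^2\int_{C_z\cap\Omega_+}|\nabla\xi|^2+L\int_{\partial B(z,\rho_+)}\xi^2\Big).
\]
Hence $\Lambda(\Omega_+)>\mu$ when $L$ is small. With $L$ fixed, consider a periodic function that vanishes on the balls $B(z,\rho_-)$, equals $1$ outside the balls $B(z,2\rho_-)$, and has gradient at most $1/\rho_-$. Its energy per cube is $O(\rho_-^{n-2})$. Multiplying it by a wide cutoff shows that $\Lambda(\Omega_-)<\mu$ when $\rho_-$ is small.

\begin{prop}\label{prop:profile}
There are constants $\epsilon,C>0$ with the following property. If $\phi$ is a positive, radial, locally Lipschitz function on $\R^n$ with $|\nabla\log\phi|\le\epsilon$, then some perforated domain carries a positive solution $U$ of \eqref{eq:lin} such that
\[
U\le\phi\ \text{ everywhere},\qquad U\ge\phi/C\ \text{ on }G .
\]
\end{prop}

The plan is to make a hole large wherever $U/\phi$ is large and small wherever it is small. The inequalities \eqref{eq:straddle} then keep the ratio bounded above and below. We first record local estimates that do not depend on the radii.

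\begin{lem}\label{lem:harnack}
There is a constant $C$ such that every positive solution of \eqref{eq:lin} on a perforated domain satisfies
\[
U\le C\,U(p_z)\ \text{ on }C_z\cap\Omega(\rho),\qquad U\ge U(p_z)/C\ \text{ on }C_z\cap G .
\]
If $U_k$ are positive solutions on $\Omega(\rho^k)$ with $U_k(p_0)=1$, then along a subsequence each radius $\rho^k_z$ converges, and $U_k$ converges locally to a positive solution on the limiting perforated domain.
\end{lem}

\begin{proof}
Let $\delta=\min(L/12,\mu^{-1/2})$. The interior Harnack inequality gives both bounds at points whose distance from the holes is at least $\delta$, and these points include $G$.

On the shell $\rho_z<r<\rho_z+\delta$, where $r=|x-z|$, put $\zeta=2-(r-\rho_z)^2/\delta^2$. Then $1\le\zeta\le2$ and $-\Delta\zeta\ge\mu\zeta$, so $U/\zeta$ obeys the maximum principle there. On the inner sphere $U/\zeta$ either vanishes or has a negative derivative along the outward normal of the domain. Its maximum is therefore attained on the outer sphere, which gives the upper bound.

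For the last statement, identify all perforated domains by diffeomorphisms that are the identity on $G$ and depend smoothly on the radii, and apply the Schauder estimates up to the boundary.
\end{proof}

Fix a continuous function $\Theta:[0,\infty)\to[\rho_-,\rho_+]$ that equals $\rho_-$ on $[0,1]$ and $\rho_+$ on $[2,\infty)$.

\begin{lem}[Periodic case]\label{lem:periodic}
Let $N\ge1$, and let $(\phi_z)$ be positive numbers that are periodic under $NL\Z^n$. There are radii $\rho$ and a positive solution $U$ of \eqref{eq:lin} on $\Omega(\rho)$, both periodic under $NL\Z^n$, such that
\begin{equation}\label{eq:feedback}
\rho_z=\Theta\big(U(p_z)/\phi_z\big)\qquad\text{for all }z .
\end{equation}
\end{lem}

\begin{proof}
Periodic families of radii form the cube $P=[\rho_-,\rho_+]^{N^n}$. For $\rho\in P$, let $\ell(\rho)$ be the first eigenvalue of $-\Delta$ with boundary operator $\Bd$ on $\Omega(\rho)/NL\Z^n$. Let $U_\rho$ be its positive eigenfunction, normalized by $U_\rho(p_0)=1$. The eigenvalue is simple, so $\ell(\rho)$ and the values $U_\rho(p_z)$ are continuous in $\rho$. Corollary \ref{cor:Lambda} gives $\ell(\rho)=\Lambda(\Omega(\rho))$.

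Choose $t_+$ so that $t_+U_\rho(p_z)/\phi_z\ge2$ for all $\rho\in P$ and all $z$. Let $\Pi$ be the nearest point projection of $\R$ onto $[0,t_+]$. By Brouwer's theorem, the map
\[
(\rho,t)\mapsto\Big(\big(\Theta(tU_\rho(p_z)/\phi_z)\big)_z,\ \Pi\big(t+\mu-\ell(\rho)\big)\Big)
\]
has a fixed point $(\rho,t)$ in $P\times[0,t_+]$. If $t=0$, then all radii equal $\rho_-$, so $\ell(\rho)<\mu$ and the second component is not fixed. If $t=t_+$, then all radii equal $\rho_+$, so $\ell(\rho)>\mu$ and again it is not fixed. Hence $0<t<t_+$, which forces $\ell(\rho)=\mu$. Take $U=tU_\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
Let $N$ be odd. Set $\phi_z=\phi(z)$ at the lattice points in the cube of side $NL$ centered at the origin, and extend periodically. Because $\phi$ is radial, adjacent lattice points on opposite sides of a face of this cube receive equal values. So $|\log(\phi_z/\phi_{z'})|\le\epsilon L$ for all adjacent $z,z'$. Let $\rho$ and $U$ be given by Lemma \ref{lem:periodic}, and put $m_z=U(p_z)/\phi_z$.

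We claim that there are $\epsilon$ and $C$, independent of $\phi$ and $N$, for which $1/C\le m_z\le C$ for all $z$. If not, there is a sequence of such configurations along which $\epsilon\to0$ and either $\max m_z\to\infty$ or $\min m_z\to0$. Translate so that the extreme value is taken at $z=0$. By Lemma \ref{lem:harnack}, the ratio of adjacent values of $m_z$ is uniformly bounded.

In the first case $m_z\to\infty$ for each fixed $z$, so \eqref{eq:feedback} gives $\rho_z\to\rho_+$. A subsequence of $U/U(p_0)$ converges to a positive solution of \eqref{eq:lin} on $\Omega_+$. Since
\[
\frac{U(p_z)}{U(p_0)}\le\frac{\phi_z}{\phi_0}\to1,
\]
Lemma \ref{lem:harnack} shows that the limit is bounded. Corollary \ref{cor:Lambda} then gives $\Lambda(\Omega_+)=\mu$. In the second case $\rho_z\to\rho_-$ for each $z$. We obtain a positive solution on $\Omega_-$, and hence $\Lambda(\Omega_-)\ge\mu$. Both conclusions contradict \eqref{eq:straddle}, which proves the claim.

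Now let $N\to\infty$. Lemma \ref{lem:harnack} yields a perforated domain and a positive solution with $\phi(z)/C\le U(p_z)\le C\phi(z)$ for all $z$. The bounds of that lemma finish the proof, after $U$ is divided by a constant.
\end{proof}

We apply the proposition to the profile of Lemma \ref{lem:phi}. The three properties below are the counterparts of three facts used in \cite{DM15}: positivity of the weighted eigenvalue, exclusion of the constants from the weighted space, and decay of the prescribed curvature.

\begin{cor}\label{cor:end}
Suppose $I(g)<\infty$. Then there are a perforated domain $\Omega_0$, a solution $U$ of \eqref{eq:lin} on $\Omega_0$ with $0<U\le1$, and a weight $W$, such that
\begin{equation}\label{eq:three}
\lambda_W(\Omega_0)>0,\qquad\int_{\Omega_0}WU^2=\infty,\qquad\int_{\Omega_0}U^2g(U)<\infty .
\end{equation}
\end{cor}

\begin{proof}
Let $\phi$ be the profile of Lemma \ref{lem:phi} for $\omega=g$. Choose $r_0$ so large that $|\phi'|\le\epsilon\phi$ for $r\ge r_0$. Redefine $\phi(r)=\phi(r_0)$ for $r\le r_0$, and regard $\phi$ as a radial function on $\R^n$. Let $\Omega_0$ and $U$ be given by Proposition \ref{prop:profile}. For $r\ge r_0$, equation \eqref{eq:phi} says that
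\begin{equation}\label{eq:balance}
r^{n-1}\phi^2g(\phi)=\sqrt{g(\phi)}=\frac1{r^{n-1}\phi^2},
\end{equation}
and this function is integrable by Lemma \ref{lem:phi}. Since $U\le\phi\le1$, the third property follows.

By \eqref{eq:balance} we may also define, for $r\ge r_0$,
\[
y(r)=\int_r^\infty\frac{dt}{t^{n-1}\phi(t)^2}.
\]
Let $W=(y'/y)^2$ on $G\setminus B_{r_0}$ and $W=0$ elsewhere. Since $\phi$ decreases, integration over $[r,2r]$ gives $y\ge cr|y'|$, so $W$ is bounded. The logarithmic derivatives of $\phi$, $y$ and $|y'|$ are all $O(1/r)$. Each of these functions therefore varies by a bounded factor on every distant cube $C_z$, and $G$ fills a fixed fraction of each cube. Consequently, for a large $r_1$,
\[
\int WU^2\ge c\int_{r_1}^\infty\Big(\frac{y'}y\Big)^2\phi^2r^{n-1}\,dr=c\int_{r_1}^\infty\frac{|y'|}{y^2}\,dr=\infty .
\]

It remains to bound the eigenvalue. Let $\xi$ be a test function on $\Omega_0$, and put $\psi=\xi/U$ on $G$. Extend $\psi$ into each ball $B(z,L/3)$ so that
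\[
\int_{C_z}|\nabla\psi|^2\le C\int_{C_z\cap G}|\nabla\psi|^2 .
\]
This is done by applying a fixed $H^1$ extension operator to $\psi$ minus its mean on $C_z\cap G$, adding the mean back, and using the Poincar\'e inequality. The extension has bounded support. On each ray from the origin, Hardy's inequality in the variable $y$ gives
\[
\int_{r_0}^\infty(\partial_r\psi)^2\phi^2r^{n-1}\,dr=\int_0^{y(r_0)}(\partial_y\psi)^2\,dy
\ge\frac14\int_0^{y(r_0)}\frac{\psi^2}{y^2}\,dy
=\frac14\int_{r_0}^\infty\Big(\frac{y'}y\Big)^2\psi^2\phi^2r^{n-1}\,dr .
\]
Combining this with \eqref{eq:picone} and the bounds on $U$, we find
\[
Q(\xi)\ge\int_GU^2|\nabla\psi|^2\ge c\int_{\R^n}\phi^2|\nabla\psi|^2\ge\frac c4\int W\phi^2\psi^2\ge\frac c4\int W\xi^2 .\qedhere
\]
\end{proof}

Note that $\Lambda(\Omega_0)=\mu$ by Corollary \ref{cor:Lambda}. So the unweighted eigenvalue does not detect the positivity in \eqref{eq:three}.

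\section{Uniqueness of Steady States}

We now prove the main result.

\begin{thm}\label{thm:main}
Let $n\ge2$ and $\alpha\in(0,\infty]$, and let $f$ be a strong KPP reaction. If $n\ge3$, assume that $f$ is regular. Then the following are equivalent:
\begin{enumerate}
\item $I(g)=\infty$.
\item Every domain in $\R^n$ carries at most one steady state.
\item Every uniformly smooth domain in $\R^n$ carries at most countably many steady states.
\end{enumerate}
\end{thm}

The main step is to produce many steady states when $I(g)<\infty$. As in \cite[Section 4]{DM15}, we prescribe the behavior at infinity and minimize over perturbations of it. The eigenvalue needs to be positive only where the absorption is negligible, so the domain may be changed freely on a bounded set. Coercivity is easier to obtain than in \cite{DM15}, because truncation keeps the minimizers between $0$ and $1$. Regularity of $f$ is not used in this step.

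\begin{prop}\label{prop:family}
Let $\Omega_0$, $U$ and $W$ be as in Corollary \ref{cor:end}. Let $\Omega$ be a domain that agrees with $\Omega_0$ outside a compact subset of an open ball $B$. Then for every $c\in(0,1]$ there is a steady state $u_c$ on $\Omega$ with
\begin{equation}\label{eq:asymp}
\int_{\Omega\setminus B}W(u_c-cU)^2<\infty ,
\end{equation}
and these steady states are pairwise distinct.
\end{prop}

\begin{proof}
Choose smooth functions $\eta,\chi:\R^n\to[0,1]$ such that $\eta^2+\chi^2=1$, $\chi$ has compact support, and $\eta=0$ near $\overline B$. Put $U_c=c\eta U$. This function takes values in $[0,1]$ and solves \eqref{eq:lin} outside a bounded set. Integration by parts therefore gives
\begin{equation}\label{eq:residual}
|Q(U_c,\xi)|\le C\sup|\xi|
\end{equation}
for all bounded test functions $\xi$.

In this proof we set $g(s)=\mu$ for $s\ge1$, and we let $H(s)=2\int_0^{|s|}tg(t)\,dt\ge0$. Consider the functional
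\[
F(\xi)=Q(\xi)+2Q(U_c,\xi)+\int_\Omega H(U_c+\xi).
\]
By \eqref{eq:three}, $F(0)\le\int U^2g(U)<\infty$.

Fix $R$ and restrict $F$ to $T(\Omega\cap B_R)$. In terms of $u=U_c+\xi$, it differs by a constant from
\[
\int_{\Omega\cap B_{R+1}}\Big(|\nabla u|^2-2\int_0^{\min(|u|,1)}f(t)\,dt\Big)+\alpha\int_{\partial\Omega\cap B_{R+1}}u^2 ,
\]
where the last term is omitted if $\alpha=\infty$. Replacing $u$ by $\min(|u|,1)$ does not increase this expression and does not change $u$ outside $B_R$. So there is a minimizing sequence with $0\le u\le1$. It is bounded in $H^1(\Omega\cap B_{R+1})$, and the direct method gives a minimizer $\xi_R$. The function $u_R=U_c+\xi_R$ takes values in $[0,1]$, solves $-\Delta u_R=f(u_R)$ in $\Omega\cap B_R$, and satisfies $\Bd u_R=0$ on $\partial\Omega\cap B_R$.

We next estimate $\xi_R$ independently of $R$. Since $|\xi_R|\le1$, $H\ge0$ and $F(\xi_R)\le F(0)$, inequality \eqref{eq:residual} gives $Q(\xi_R)\le C$. The identity
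\[
Q(\eta\xi_R)+Q(\chi\xi_R)=Q(\xi_R)+\int\big(|\nabla\eta|^2+|\nabla\chi|^2\big)\xi_R^2 ,
\]
together with $Q(\chi\xi_R)\ge-\mu\int\chi^2$, then gives $Q(\eta\xi_R)\le C$. Now $\eta\xi_R\in T(\Omega\setminus B)$, and $\lambda_W(\Omega\setminus B)\ge\lambda_W(\Omega_0)>0$. Hence
\[
\int W\eta^2\xi_R^2\le C .
\]

By local elliptic estimates, a subsequence of the $u_R$ converges as $R\to\infty$ to a solution $u_c$ of \eqref{eq:kpp} with $0\le u_c\le1$. Since $\eta=1$ outside a bounded set, Fatou's lemma gives \eqref{eq:asymp}. Because $\int_{\Omega\setminus B}WU^2=\infty$, no function satisfies \eqref{eq:asymp} for two values of $c$, and the zero function satisfies it for no $c>0$. So the $u_c$ are distinct and nonzero, and they are positive by the strong maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is immediate that 2 implies 3.

\textbf{(3 implies 1.)} If $I(g)<\infty$, then $n\ge3$. Corollary \ref{cor:end} and Proposition \ref{prop:family} give a continuum of steady states on the uniformly smooth domain $\Omega_0$.

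\textbf{(1 implies 2.)} Let $u$ and $v$ be steady states on $\Omega$. Both are at most $1$ by Lemma \ref{lem:one}. Fix $\kappa>1$ and define the gauge
\begin{equation}\label{eq:omegak}
\omega_\kappa(s)=\min_{s\le t\le1}\big(g(t)-g(t/\kappa)\big).
\end{equation}
We claim that $I(\omega_\kappa)=\infty$. This is automatic if $n=2$. If $n\ge3$, then \eqref{eq:regular} and the strict monotonicity of $g$ give a $c>0$ with $g(t)-g(t/\kappa)\ge cg(t)$ on $(0,1]$. Hence $\omega_\kappa\ge cg$, and the claim follows.

Apply Lemma \ref{lem:compare} with $a=\mu-g(u)$ and $a'=\mu-g(v)$. Where $h=(v-\kappa u)_+$ is positive we have $u<v/\kappa$ and $h\le v$, so
\[
(a-a')\,vh\ge\big(g(v)-g(v/\kappa)\big)h^2\ge\omega_\kappa(h)\,h^2 .
\]
Thus $h$ satisfies \eqref{eq:cacc}, and Lemma \ref{lem:liouville} gives $v\le\kappa u$. Letting $\kappa\to1$ and exchanging the roles of $u$ and $v$, we obtain $u=v$.
\end{proof}

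The proof shows that, whether or not $f$ is regular, uniqueness holds on every domain as soon as $I(\omega_\kappa)=\infty$ for all $\kappa>1$.

\section{Spectral Classification}

We finish by sorting domains according to the sign of $\Lambda(\Omega)-\mu$. The first statement below and the existence assertion in the third are due to Berestycki and Graham.

\begin{thm}\label{thm:class}
Let $n\ge2$ and $\alpha\in(0,\infty]$, and let $f$ be a strong KPP reaction. The following hold for uniformly smooth domains in $\R^n$.
\begin{enumerate}
\item A domain with $\Lambda(\Omega)>\mu$ carries no steady state.
\item If $I(g)=\infty$, a domain with $\Lambda(\Omega)=\mu$ carries no steady state. If $I(g)<\infty$, some such domain carries a continuum of them.
\item A domain with $\Lambda(\Omega)<\mu$ carries a steady state. It is unique if $n=2$, or if $f$ is regular and $I(g)=\infty$. If $I(g)<\infty$, some such domain carries a continuum of them.
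\end{enumerate}
\end{thm}

\begin{proof}
If $u$ is a steady state, then \eqref{eq:cut} with $a=\mu-g(u)$ gives
\[
\int\chi^2u^2\big(\Lambda(\Omega)-\mu+g(u)\big)\le\int|\nabla\chi|^2u^2 .
\]
The nonexistence assertions in 1 and 2 follow from Lemma \ref{lem:liouville} with the gauge $\Lambda(\Omega)-\mu+g$. In 3, existence is proved in \cite{BG22} and uniqueness is Theorem \ref{thm:main}.

Suppose $I(g)<\infty$. The domain $\Omega_0$ of Corollary \ref{cor:end} has $\Lambda(\Omega_0)=\mu$. By filling in finitely many of its holes we obtain a uniformly smooth domain $\Omega_1$ containing a ball whose first Dirichlet eigenvalue is less than $\mu$. Then $\Lambda(\Omega_1)<\mu$. Proposition \ref{prop:family} applies to both domains.
\end{proof}

If $g(s)\sim c\,s^{p-1}$ with $c>0$ and $p>1$, then $f$ is regular, and $I(g)=\infty$ exactly when $(n-2)(p-1)\le4$. If $f$ is $C^2$, then $g(s)=-\frac12f''(0)s+o(s)$. This gives the following.

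\begin{cor}
Let $n\ge2$ and $\alpha\in(0,\infty]$.
\begin{enumerate}
\item For $f(s)=s-s^p$, uniqueness holds on every domain in $\R^n$ if and only if $(n-2)p\le n+2$. This means $n\le6$ for the Fisher reaction $s-s^2$, and $n\le4$ for the Allen--Cahn reaction $s-s^3$.
\item If $n\le6$, uniqueness holds on every domain for every $C^2$ strong KPP reaction with $f''(0)<0$.
\item If $n\ge7$, then for every $C^2$ strong KPP reaction there is a uniformly smooth domain with a continuum of steady states.
\end{enumerate}
\end{cor}

The borderline exponent $(n+2)/(n-2)$ is that of the scalar curvature equation. The criterion also resolves logarithmic corrections to it: if $n\ge3$ and $g(s)\sim s^{4/(n-2)}|\log s|^{-b}$, then uniqueness holds on every domain exactly when $b\le(2n-2)/(n-2)$.

The domains of Section \ref{sec:ground} are tuned to the value of $\mu$. Our last result shows that some tuning is unavoidable.

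\begin{prop}\label{prop:countable}
Let $\Omega$ be any domain and $f$ any strong KPP reaction. There are at most countably many $t>0$ for which the reaction $tf$ has more than one steady state on $\Omega$.
\end{prop}

\begin{proof}
Let $t<t'$, and let $v$ and $u$ be steady states for $tf$ and $t'f$ respectively. Fix $\kappa>1$. Where $v>\kappa u$ we have $u<1/\kappa$, and so
\[
t'\frac{f(u)}u-t\frac{f(v)}v\ge(t'-t)\frac{f(u)}u\ge(t'-t)\,\kappa f(1/\kappa)>0 .
\]
By Lemma \ref{lem:compare}, $(v-\kappa u)_+$ satisfies \eqref{eq:cacc} with a constant gauge, and therefore vanishes. Hence $v\le u$.

Fix a countable dense subset of $\Omega$. If $tf$ has two steady states, they differ at some point $x$ of this subset, and their values at $x$ bound a nonempty open interval. For a fixed $x$, the ordering just proved shows that intervals belonging to different $t$ are disjoint. So each $x$ accounts for at most countably many $t$.
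\end{proof}

\end{document}
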